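# Exact spectrum and convergent expansions for the kinetic Fokker–Planck equation with absorbing boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the equation $f_t+vf_x=f_{vv}$ on an interval with absorbing boundary conditions. The eigenvalues are exactly the zeros and poles of one Painlevé III transcendent, and the optimal decay rate is its first pole. Although the generator is not self-adjoint, every solution equals its eigenfunction series for every $t>0$. Near the singular boundary point $(0,0)$, every solution is $x^{1/6}$ times a holomorphic function of $(t,x^{1/3},v/x^{1/3})$.

## 1. Introduction

Let $\Omega=(0,1)\times\mathbb R$. We study

$$f_t+vf_x=f_{vv}\ \text{ in }\Omega,\qquad f|_{x=0,\,v>0}=f|_{x=1,\,v<0}=0,\qquad f|_{t=0}=f_0. \tag{1}$$

### Previous results

Hwang, Jang and Velázquez [3] proved that (1) is well posed for $0\le f_0\in L^1\cap L^\infty$. They showed that solutions are smooth away from the singular points $(0,0)$ and $(1,0)$, belong to $C^{\alpha,3\alpha}_{x,v}$ for $\alpha<1/6$, and decay exponentially at an unspecified rate.

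*Regularity.* The sharp exponent $1/6$ is now known; see Ramil [11], Zhu [14] and Kim–Weidner [5]. Kim and Weidner also prove asymptotic expansions at the singular set of every kinetic order below $7/2$, and remark that their method extends to higher finite orders. In [6] they prove optimal boundary Harnack estimates and a Hopf lemma for nonnegative solutions. Their results allow variable coefficients and higher dimensions, which we do not consider.

*Long times.* Lelièvre, Ramil and Reygner [7, 8] proved that the semigroup is compact and has a simple principal eigenvalue with a spectral gap. Ramil [11] obtained two-sided bounds for its kernel. Burkhardt [2] computed the principal eigenvalue numerically from an integral equation. Up to scaling, this eigenvalue is the small ball constant of integrated Brownian motion studied in [4].

To my knowledge, there has been no description of the rest of the spectrum, no proof that the eigenfunctions are complete, and no convergent expansion at the singular set.

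### New results

Write the solution of (1) as $f(t)=S_tf_0$. Let $p_t(z,z')$ be the kernel of $S_t$, and let $-P$ be its generator on $L^2(\Omega)$. For $z=(x,v)$ put $z^*=(x,-v)$ and $Jz=(1-x,-v)$. Consider the following form of the third Painlevé equation:

$$\Big(\lambda\frac{d}{d\lambda}\Big)^2\log w=\frac34\Big(\frac{\lambda}{w^2}+\lambda^2w^2\Big),\qquad w(0)=w_0:=12^{-1/6}\,\frac{\Gamma(1/3)}{\Gamma(2/3)}. \tag{2}$$

It has a unique solution holomorphic near $0$, and this solution is meromorphic on $\mathbb C$ (Proposition 7).

**Theorem 1 (the spectrum).** The spectrum of $P$ is the set of zeros and poles of $w$. Every eigenvalue is algebraically simple. Its eigenfunction is even under $J$ at a pole and odd at a zero. Order the eigenvalues $\lambda_1,\lambda_2,\dots$ by modulus. Then $\lambda_1$ is the smallest positive pole of $w$, and

$$|\arg\lambda_j|<\frac\pi3,\qquad \limsup_{j\to\infty}|\arg\lambda_j|=\frac\pi3,\qquad |\lambda_j|\asymp j^{2/3},\qquad \min_{i\ne j}|\lambda_i-\lambda_j|\ge c|\lambda_j|^{1/4}. \tag{3}$$

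**Theorem 2 (eigenfunction expansion).** The eigenfunctions $\phi_j$ can be normalized so that $\int_\Omega\phi_i(z)\phi_j(z^*)\,dz=\delta_{ij}$. They satisfy $\|\phi_j\|_{L^1\cap L^\infty}\le \exp(C|\lambda_j|^{3/4})$, and for every $t>0$,

$$p_t(z,z')=\sum_j e^{-\lambda_jt}\phi_j(z)\phi_j(z'^*). \tag{4}$$

For $f_0\in L^p(\Omega)$, $1\le p\le\infty$,

$$f(t)=\sum_j\alpha_je^{-\lambda_jt}\phi_j,\qquad \alpha_j=\int_\Omega f_0(z)\phi_j(z^*)\,dz. \tag{5}$$

This series converges absolutely in $L^1\cap L^\infty$, locally uniformly in the complex sector $|\arg t|<\pi/6$.

Define the entire function

$$U(\zeta)=\sum_{n\ge0}\frac{\operatorname{Ai}^{(n)}(0)}{n!\,\Gamma(7/6-n/3)}\,\zeta^n .$$

**Theorem 3 (the singular set).** There is $\xi_0>0$ such that the following holds for every $f_0\in L^p(\Omega)$. The solution is real analytic in $(0,\infty)\times\Omega$. For $t>0$, $0<x<\xi_0^3$ and $v\in\mathbb R$,

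$$f(t,x,v)=x^{1/6}\,F\big(t,\,x^{1/3},\,v/x^{1/3}\big),$$

where $F$ is holomorphic on $\{|\arg t|<\pi/6\}\times\{|\xi|<\xi_0\}\times\mathbb C$. Moreover,

$$F(t,0,\zeta)=\mathfrak c(t)\,U(\zeta),\qquad \mathfrak c(t)=\sum_j\alpha_j\sqrt{4\pi\lambda_j/3}\;e^{-\lambda_jt},$$

for a suitable choice of the signs of the $\phi_j$. If $f_0\ne0$, the zeros of $\mathfrak c$ are isolated. The corresponding statements at $(1,0)$ follow by applying $J$.

Thus the expansion at the singular point converges, uniformly for bounded $v/x^{1/3}$. The exponent $1/6$ is attained by every nonzero solution, of any sign, outside a discrete set of times.

**Corollary 4 (exact decay).** Let $0\ne f_0\in L^p(\Omega)$. Then some $\alpha_j$ is nonzero. With $\kappa=\min\{\operatorname{Re}\lambda_j:\alpha_j\ne0\}$,

$$\|f(t)\|_{L^1}\asymp\|f(t)\|_{L^\infty}\asymp e^{-\kappa t}\qquad(t\ge1),$$

with constants depending on $f_0$. If $f_0\ge0$, then $\kappa=\lambda_1$. In particular, no nonzero solution decays faster than exponentially, and (1) has backward uniqueness. The $\phi_j$ span a dense subspace of $L^p$ for $p<\infty$.

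By scaling, (5) also gives, for a standard Brownian motion $B$,

$$\mathbb P\Big(\sup_{t\le1}\Big|\int_0^tB_r\,dr\Big|<\varepsilon\Big)\sim C\exp\big(-\tfrac12\lambda_1\varepsilon^{-2/3}\big)\qquad(\varepsilon\to0).$$

As a numerical check, which is not used in the proofs, the first twelve Taylor coefficients of $\log w$ indicate $\lambda_1\approx1.3904$. This agrees with the value $2^{1/3}\cdot1.1036$ obtained by rescaling the constant in [2].

### Method and credit

The Airy identities in Lemma 12 go back to the half-line solutions of Marshall–Watson [9] and Burkhardt [1]. Matching Airy expansions at the two walls is the idea of [2]. The determinant identities in Lemma 5 belong to the theory of McCoy–Tracy–Wu [10] and Tracy–Widom [12]. We prove both lemmas, and quote one connection formula, (11).

The new steps are the identification of the spectrum with the zeros of these determinants, the separation of those zeros, and a bound $\exp(C|\lambda|^{3/4})$ for the resolvent kernel. General determinant estimates give only the exponent $3/2$, which is too weak for (4).

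Throughout, $c$ and $C$ denote positive constants that may change from line to line.

## 2. Preliminaries

Let $Z_t=(X_t,V_t)$ solve $dX=-V\,dt$, $dV=\sqrt2\,dB$, and let $T$ be its exit time from $\Omega$. For $z=(x,v)$ and $z'=(y,u)$, its free transition density is

$$p_t^0(z,z')=\frac{\sqrt3}{2\pi t^2}\exp\Big(-\frac{3(x-y-t(u+v)/2)^2}{t^3}-\frac{(u-v)^2}{4t}\Big).$$

Set $S_tf_0(z)=\mathbb E_z[f_0(Z_t);\,t<T]$. By [7], $S_t$ has a continuous kernel on $\Omega^2$ with $0<p_t\le p_t^0$ and $p_t(z,z')=p_t(z'^*,z^*)$. The last identity says that $S_tf_0$ is the density of the killed process $Z^*$ with initial density $f_0$. Itô's formula then gives the weak formulation of (1), so $S_tf_0$ is the unique solution of [3].

The semigroup is contractive on $L^p$, and strongly continuous if $p<\infty$. Since $p^0_t\le t^{-2}$ and $\iint_{\Omega^2}p_t^0=1/t$, it is Hilbert–Schmidt on $L^2$ and

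$$\|S_t\|_{L^2\to L^\infty}\le1/t,\qquad \|S_t\|_{L^\infty\to L^1}\le1/t. \tag{6}$$

Hence $P$ has compact resolvent, its eigenfunctions are bounded and continuous, and $0$ is not an eigenvalue. By Jentzsch's theorem on strictly positive kernels (see also [8]), one eigenvalue is real and has a positive eigenfunction, and all others have larger real part.

We use four standard facts about the Airy function:

- $\operatorname{Ai}$ is bounded on $\mathbb R$.
- $|\operatorname{Ai}(z)|\le Ce^{|z|^{3/2}}$ on $\mathbb C$.
- $\operatorname{Ai}(z)\sim(2\sqrt\pi)^{-1}z^{-1/4}e^{-\frac23z^{3/2}}$ in closed subsectors of $|\arg z|<\pi$.
- $\operatorname{Ai}(z)+\omega\operatorname{Ai}(\omega z)+\bar\omega\operatorname{Ai}(\bar\omega z)=0$, where $\omega=e^{2\pi i/3}$.

All pairings $\langle f,g\rangle=\int fg$ are bilinear, and $(f\otimes g)h=\langle g,h\rangle f$.

## 3. Two Fredholm determinants

For $\operatorname{Re}k>0$ let $e_k(r)=e^{-kr}\in L^2(0,\infty)$. For $a,b\in\mathbb C\setminus(-\infty,0]$, let $\mathcal C_{a,b}$ be the following contour in the right half-plane. It leaves $0$ along $\arg k=\frac12\arg b$, follows an arc of $|k|=1$, and goes to infinity along $\arg k=-\frac12\arg a$. Put

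$$E(k)=(2\pi)^{-1/2}e^{-(ak+b/k)/2},\qquad H(a,b)=\int_{\mathcal C_{a,b}}E(k)^2\,e_k\otimes e_k\,dk .$$

The integral converges in trace norm. By Cauchy's theorem the contour may locally be held fixed, so $H$ is holomorphic in $(a,b)$.

For $a,b>0$, a dilation shows that $\det(I\pm H)$ depends only on $\mu=ab$. By analytic continuation,

$$\det(I\pm H(a,b))=\tau_\pm(\mu),$$

where $\tau_\pm$ are holomorphic on the sector $|\arg\mu|<2\pi$ of the logarithmic surface.

If $|\arg\mu|<\pi$, take $a=b=\sqrt\mu$ and integrate over $(0,\infty)$. The Laplace transform has norm $\sqrt\pi$ on $L^2(0,\infty)$, so $\|H\|\le1/2$. This persists for $|\arg\mu|=\pi$ by continuity. Estimating the trace norm of the same integral as well, we obtain

$$\tau_\pm\ne0\ \text{ for }|\arg\mu|\le\pi,\qquad \tau_\pm=1+O(e^{-c|\mu|^{1/2}})\ \text{ as }\mu\to\infty,\ |\arg\mu|\le\tfrac{3\pi}4. \tag{7}$$

Let primes denote $d/d\mu$, and define

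$$\eta=\tau_-/\tau_+,\qquad q_\pm=\tau_\pm'/\tau_\pm,\qquad \chi=b\,\eta'/\eta,\qquad R_\pm=(I\pm H)^{-1}.$$

With $h=\int_{\mathcal C_{a,b}}E^2e_k\,dk$, define also

$$Q_\pm(k)=E(k)\big(1\mp\langle e_k,R_\pm h\rangle\big),\qquad N_\pm(k,l)=E(k)E(l)\langle e_k,R_\pm e_l\rangle .$$

**Lemma 5.** As meromorphic functions,

$$\partial_aQ_\pm=\pm\chi Q_\pm-\tfrac k2Q_\mp,\qquad \partial_aN_\pm(k,l)=-\tfrac12Q_\pm(k)Q_\pm(l), \tag{8}$$

$$(\mu q_\pm)'=\tfrac14(1-\eta^{\pm2}),\qquad q_+'+q_-'=-(\eta'/\eta)^2. \tag{9}$$

*Proof.* It suffices to take $a,b,k,l>0$. Let $\mathcal Tg=\int_0^\infty E(k)g(k)e_k\,dk$. Then $H=\mathcal T\mathcal T^\top$, and $K=\mathcal T^\top\mathcal T$ has kernel $E(k)E(l)/(k+l)$. Consequently

$$\tau_\pm=\det(I\pm K),\qquad W_\pm:=(I\pm K)^{-1}=I\mp N_\pm,\qquad Q_\pm=W_\pm E.$$

Let $M$ be multiplication by $k$. The functions below decay faster than any power at $0$ and $\infty$, so $M^{\pm1}$ can be applied freely. We have

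$$MK+KM=E\otimes E,\qquad \partial_aK=-\tfrac12E\otimes E,\qquad \partial_bK=-\tfrac12M^{-1}E\otimes M^{-1}E.$$

Thus $\partial_aW_\pm=\pm\frac12Q_\pm\otimes Q_\pm$, which is the second identity in (8).

Put $m_\pm=\langle E,Q_\pm\rangle$. Then $\partial_a\log\tau_\pm=\mp m_\pm/2$, so $\chi=(m_++m_-)/2$. Applying $MK+KM=E\otimes E$ to $Q_\mp$ gives $W_\pm ME=MQ_\mp\mp m_\mp Q_\pm$. Substituting this into $\partial_aQ_\pm=\pm\frac12m_\pm Q_\pm-\frac12W_\pm ME$ proves the first identity in (8).

It follows that $\partial_am_\pm=\pm\chi m_\pm-\frac12\langle ME,Q_++Q_-\rangle$. Hence $\partial_a^2\log(\tau_+\tau_-)=-\chi^2$, which is the second identity in (9).

Finally, put $n_\pm=\langle M^{-1}E,Q_\pm\rangle$. Then $\partial_bm_\pm=-n_\pm\pm n_\pm^2/2$, so

$$(\mu q_\pm)'=\partial_a\partial_b\log\tau_\pm=\tfrac14\big(1-(1\mp n_\pm)^2\big).$$

The operator $MKM^{-1}=E\otimes M^{-1}E-K$ has the same Fredholm series as $K$. Therefore $\tau_\mp=\det(I\pm K\mp E\otimes M^{-1}E)=\tau_\pm(1\mp n_\pm)$. ∎

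Two consequences of (9) are

$$\eta''=-2q_+'\,\eta,\qquad \mu\,\eta'^2=\tfrac14(1-\eta^2)^2+(q_++q_-)\eta^2. \tag{10}$$

The system (9) is invariant under exchanging $\tau_+$ and $\tau_-$. We use this symmetry several times.

Suppose $\tau_-(\mu_0)=0$. Then $(\mu q_-)'$ has a double pole at $\mu_0$, so $\eta$ has a simple zero there. Hence $(\mu q_+)'$ is regular and $\tau_+(\mu_0)\ne0$. By symmetry, **all zeros of $\tau_+\tau_-$ are simple**.

Call $(a,b)$ *admissible of size* $\Lambda\ge1$ if $|a|,|b|\in[\Lambda/2,2\Lambda]$ and $|\arg a|,|\arg b|\le7\pi/8$. For a constant $L>1$ let

$$\Sigma=\{k:\ 1/L\le|k|\le L,\ |\arg k|\le7\pi/16\}.$$

Write $H=H_0+H_1$, where $H_1$ is the integral over $\mathcal C_{a,b}\cap\Sigma$.

**Lemma 6.** One can fix $L$ so that $\|H_0\|_{\rm tr}\le1/2$ for all admissible pairs. Moreover, $|\tau_\pm(ab)|\le e^{C\Lambda^2}$.

*Proof.* For large $L$ we have $\operatorname{Re}(ak+b/k)\ge c\Lambda(|k|+|k|^{-1})$ on $\mathcal C_{a,b}\setminus\Sigma$. This gives the first claim.

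The map $k\mapsto e_k$ is a power series in $(k-1)/(k+1)$, converging geometrically on $\Sigma$. Truncating it shows that the singular values of $H_1$ satisfy $s_n\le e^{C\Lambda-cn}$. Hence $|\tau_\pm|\le e^{1/2}\prod_n(1+2s_n)\le e^{C\Lambda^2}$. ∎

We quote the McCoy–Tracy–Wu connection formula [10]:

$$\eta(\mu)\sim\frac{\Gamma(1/3)}{\Gamma(2/3)}\Big(\frac{\sqrt\mu}{4}\Big)^{1/3}\qquad(\mu\to0^+). \tag{11}$$

In the notation of [13, §1], this is the formula for $e^{q_2}$ with $n=2$, $t=\sqrt\mu/2$ and coupling $1/(2\pi)$, for which $\alpha_1=5/6$ and $\alpha_2=13/6$.

From now on we link the variables by

$$s=-\lambda,\qquad \mu=\tfrac43s^{3/2},\qquad \sigma=\sqrt\mu,\qquad \beta=\mu/2,\qquad |\arg s|<\tfrac{4\pi}3 .$$

**Proposition 7.** Problem (2) has a unique holomorphic solution near $0$. There are entire functions $D_\pm$ with $D_\pm(0)=1$, and constants $c_\pm\neq0$ and $\nu_\pm$, such that

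$$\tau_\pm=c_\pm s^{\nu_\pm}e^{\mu/4}D_\pm(\lambda),\qquad w=w_0D_-/D_+,\qquad \log|D_\pm(\lambda)|\le C(1+|\lambda|^{3/2}).$$

*Proof.* For $y=\log(w/w_0)$, equation (2) reads $(\lambda\partial_\lambda)^2y=\mathcal F(\lambda,y)$, with $\mathcal F$ entire and $\mathcal F(0,y)=0$. Together with $y\to0$ at the origin, this is equivalent to

$$y(\lambda)=\int_0^1\mathcal F(r\lambda,y(r\lambda))\log\frac1r\,\frac{dr}r .$$

The right side is a contraction on the unit ball of bounded holomorphic functions on a small disc. It is also a contraction on the unit ball of continuous functions on a small interval $[-\delta,0]$. This gives existence and uniqueness in both classes.

For $s>0$ put $\tilde w(\lambda)=s^{-1/4}\eta$. By (9),

$$(\lambda\partial_\lambda)^2\big(\log\tau_+-\tfrac\mu4\big)=-\tfrac34\lambda^2\tilde w^2,\qquad (\lambda\partial_\lambda)^2\big(\log\tau_--\tfrac\mu4\big)=\tfrac34\lambda\tilde w^{-2}.$$

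So $\tilde w$ solves the equation in (2), and $\tilde w\to w_0$ by (11). Thus $\tilde w=w$ for small $s>0$.

Both right sides above are therefore holomorphic at $0$ and vanish there. Integrating twice gives the factorization, with $D_\pm$ holomorphic near $0$. The factorization extends $D_\pm$ to $|\arg s|<4\pi/3$. Where this sector overlaps itself, the two determinations agree near $0$, and hence everywhere. So $D_\pm$ are entire. Lemma 6 gives the growth bound. ∎

## 4. The zeros and a bound for the inverse

Let $\lambda_j$ denote the zeros of $D=D_+D_-$, ordered by modulus. Section 6 identifies them with the eigenvalues. By (7), $|\arg\lambda_j|<\pi/3$. By Jensen's formula, their counting function satisfies $n(r)\le Cr^{3/2}$. Differentiating the Hadamard product and using $d\mu/ds=2\sqrt s$ gives

$$|q_\pm|\le C+Cr^{-1/2}\sum_{\substack{D_\pm(\lambda_j)=0\\|\lambda_j|\le2r}}\frac1{|\lambda-\lambda_j|},\qquad r=|\lambda|\ge1. \tag{12}$$

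**Lemma 8.** We have $|\lambda_j|\asymp j^{2/3}$ and $\limsup|\arg\lambda_j|=\pi/3$.

*Proof.* On $\arg s=\pi/2$, (7) and Proposition 7 give $\log|D|\ge cr^{3/2}$ for large $r$. On the other hand, the Hadamard product gives, for any $A>1$,

$$\log|D|\le Cr+C\sum_j\min\Big(\frac r{|\lambda_j|},\frac{r^2}{|\lambda_j|^2}\Big)\le Cr+CA^{-1/2}r^{3/2}+CA\,n(Ar).$$

Taking $A$ large yields $n(r)\asymp r^{3/2}$ for large $r$.

Suppose the limit superior is smaller than $\pi/3$. By (12), $\log\tau_+$ is then holomorphic and of polynomial growth in a sector $|\arg(s-r_0)|<\vartheta$ with $\vartheta>2\pi/3$. It is $O(e^{-cs^{3/4}})$ on the positive axis, and $3/4>\pi/(2\vartheta)$. The Phragmén–Lindelöf principle forces it to vanish identically. But $\tau_+>1$ for $s>0$, since $H$ is then nonnegative and nonzero. ∎

**Lemma 9.** Suppose $|\mu_0|\ge1$, $|\eta(\mu_0)|\le\frac12$ and $|\eta'(\mu_0)|\le|\mu_0|^{-1/2}$. Put $\ell^2=|\mu_0|/(1+|q_+(\mu_0)|)$. Then $|\eta|\le1$ on the disc $|\mu-\mu_0|\le\ell/10$. If $\eta(\mu_0)=0$, this disc contains no other zero of $\tau_+\tau_-$.

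*Proof.* Consider a concentric disc of radius $\varrho\le\ell/10$ on which $|\eta|\le1$. There (9) gives $|(\mu q_+)'|\le1/2$. Hence $|q_+|\le2(1+|q_+(\mu_0)|)$ and $|q_+'|\le5\ell^{-2}$. By (10), $|\eta''|\le10\ell^{-2}|\eta|$. Taylor's formula then gives $|\eta|\le\frac12+\frac1{10}+\frac1{20}<1$. By continuity we may take $\varrho=\ell/10$.

If $\eta(\mu_0)=0$, the same differential inequality gives

$$|\eta(\mu)-\eta'(\mu_0)(\mu-\mu_0)|\le\tfrac1{19}|\eta'(\mu_0)(\mu-\mu_0)|.$$

So $\eta$ has no pole and no further zero in the disc. ∎

**Proposition 10.** We have $|\lambda_i-\lambda_j|\ge c|\lambda_j|^{1/4}$ for $i\ne j$. Fix $\delta>0$ so that the discs $\Delta_j=\{|\lambda-\lambda_j|<\delta|\lambda_j|^{1/4}\}$ have disjoint closures. For large $\lambda$ outside these discs,

$$|\eta'/\eta|\le C|\mu|^{-1/2}. \tag{13}$$

*Proof.* Define

$$d_j=\min\Big(1,\ |\lambda_j|^{-1/4}\min_{i\ne j}|\lambda_i-\lambda_j|\Big),\qquad d(r)=\min_{|\lambda_j|\le r}d_j .$$

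Let $\lambda_j$ be a large zero of $D_\mp$, and let $\mu_j$ be a corresponding value of $\mu$. By (10) and symmetry, $\eta^{\pm1}$ vanishes at $\mu_j$ with derivative of modulus $\frac12|\mu_j|^{-1/2}$. Lemma 9 therefore gives

$$d_j\ge c\,(1+|q_\pm(\mu_j)|)^{-1/2}. \tag{14}$$

Put $r=|\lambda_j|$. Bounding every term of (12) by $(d_jr^{1/4})^{-1}$ gives $|q_\pm(\mu_j)|\le Cr^{3/4}/d_j$. With (14), this yields the preliminary bound $d(r)\ge cr^{-3/4}$.

We now improve it. The zeros with modulus in $[r/2,2r]$ are separated by $\varrho=c\,d(2r)r^{1/4}$. By comparison of areas, the $n$-th nearest of them to $\lambda_j$ is at distance at least $c\varrho\sqrt n$. There are at most $Cr^{3/2}$ of them, so they contribute at most $Cr^{1/2}/d(2r)$ to the sum in (12). The smaller zeros contribute at most $Cr^{1/2}$. Thus $|q_\pm(\mu_j)|\le C/d(2r)$.

By (14) and monotonicity, $d(r)\ge c\,d(2r)^{1/2}$, where we decrease $c\le1$ to cover the finitely many small zeros. Iterating and using the preliminary bound,

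$$d(r)\ge c^2\,d(2^nr)^{2^{-n}}\longrightarrow c^2\qquad(n\to\infty).$$

This proves the separation.

The same area count now gives $|q_\pm|\le C$ outside the discs. Suppose $|\eta|$ is small at a point $\mu_0$ outside them. By (10), $\frac14\le|\mu_0|^{1/2}|\eta'(\mu_0)|\le1$. By Lemma 9, $0<|\eta|\le1$ on a disc of radius $c|\mu_0|^{1/2}$ about $\mu_0$. The gradient estimate for the nonnegative harmonic function $-\log|\eta|$ gives

$$\tfrac14\le|\mu_0|^{1/2}|\eta'(\mu_0)|\le C|\eta(\mu_0)|\log\frac1{|\eta(\mu_0)|}.$$

Hence $|\eta|\ge c$ outside the discs. By symmetry, $|\eta|\le C$ there. Now (10) gives (13). ∎

**Proposition 11.** If $|s|$ is large, $|\arg s|\le9\pi/8$ and $-s\notin\bigcup_j\Delta_j$, then $\|R_\pm(\sigma,\sigma)\|\le e^{C|\sigma|}$.

*Proof.* Fix $b=\sigma$. Move $a$ from $\bar\sigma$ to $\sigma$ along the arc of $|a|=|\sigma|$ that crosses the positive axis. The value of $\lambda$ corresponding to $\mu=ab$ moves along a circle. Replace each passage through a disc $\Delta_j$ by the shorter arc of $\partial\Delta_j$.

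These detours move $a$ by $O(1)$ and multiply the length by a bounded factor. The resulting path has length $O(|\sigma|)$ and consists of admissible pairs of size $|\sigma|$. By (13), $|\chi|\le C$ along it.

At $a=\bar\sigma$ the contour $\mathcal C_{a,b}$ is a single ray, on which $\operatorname{Re}(ak+b/k)\ge c|\sigma|(|k|+|k|^{-1})$. Hence $\|H\|\le1/2$ and $\|h\|\le1$ there. So $|Q_\pm(k)|$ and $|N_\pm(k,l)|$ are at most $e^{C|\sigma|}$ for $k,l\in\Sigma$. By (8) and Gronwall's inequality, bounds of the same form hold at $a=\sigma$.

It follows that $\|H_1R_\pm H_1\|\le e^{C|\sigma|}$. Put $R^0=(I\pm H_0)^{-1}$, so that $\|R^0\|\le2$. The identity

$$R_\pm=R^0\mp R^0H_1R^0+R^0H_1R_\pm H_1R^0$$

finishes the proof. ∎

## 5. The resolvent kernel

Put

$$\psi_k(v)=k^{-1/6}\operatorname{Ai}(k^{1/3}v+sk^{-2/3}).$$

The functions $e^{\pm kx}\psi_k(\pm v)$ are annihilated by $v\partial_x-\partial_v^2+s$. Let $\mathcal K$ be a Hankel loop: it comes from $\infty e^{-i\pi}$, follows a circle about $0$ counterclockwise, and returns to $\infty e^{i\pi}$.

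**Lemma 12.** Let $s,l>0$ and $G_s^0=\int_0^\infty e^{-st}p_t^0\,dt$.

(a) If $\pm(x-y)>0$, then $G^0_s(z,z')=\int_0^\infty e^{-k|x-y|}\psi_k(\mp v)\psi_k(\mp u)\,dk$.

(b) If $x>0$, $v\in\mathbb R$ and the radius of $\mathcal K$ exceeds $|l|$, then

$$e^{lx+\beta/l}\psi_l(v)-\frac1{2\pi}\int_0^\infty\frac{e^{-kx-\beta/k}\psi_k(-v)}{k+l}\,dk=\frac1{2\pi i}\int_{\mathcal K}\frac{e^{kx+\beta/k}\psi_k(v)}{k-l}\,dk. \tag{15}$$

(c) The left side of (15) vanishes for $x=0$, $v\ge0$.

*Proof.* (a) By symmetry and translation, assume $x>y=0$. Put $m=(u+v)/2$. Multiply two copies of $\operatorname{Ai}(z)=\frac1{2\pi i}\int_{\operatorname{Re}p=1}e^{p^3/3-zp}dp$, and do the Gaussian integral in the difference of the two variables. After rescaling and deforming the contour,

$$\psi_k(-v)\psi_k(-u)=\frac1{2\pi i}\int\frac{e^{k^2t^3/12+ktm-st-(u-v)^2/(4t)}}{\sqrt{4\pi t}}\,dt,$$

where the path consists of the rays $\arg t=\pm\pi/3$, oriented upwards.

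For $\arg t=\pm\vartheta$ with $0\le\vartheta\le\pi/3$, let $I_\pm(t)$ be the integral of $e^{k^2t^3/12+ktm-kx}$ along the ray $\arg k=\pm(\pi/3-\vartheta)$. The real part of the exponent is at most

$$-|k|^2|t|^3/24+|ktm|-|k|x/2\le C-|k|x/4,$$

as one sees by treating $|tm|\le x/4$ and $|tm|>x/4$ separately. So $I_\pm$ are bounded and holomorphic in their sectors.

We may therefore integrate the product formula against $e^{-kx}dk$ and rotate both $t$-rays onto $(0,\infty)$. There $I_+-I_-$ is a full Gaussian integral, equal to $i\sqrt{12\pi/t^3}\,e^{-3(x-tm)^2/t^3}$. This gives (a).

(b), (c) The function $\Phi(k)=e^{\beta/k}\psi_k(v)$ is holomorphic for $|\arg k|<\pi$. By the Airy asymptotics, it is bounded as $k\to0$, up to both sides of the cut. The three-term identity gives

$$\Phi(ke^{i\pi})-\Phi(ke^{-i\pi})=-i\,e^{-\beta/k}\psi_k(-v)\qquad(k>0).$$

Collapsing $\mathcal K$ onto the cut proves (b). If $v\ge0$, then $\Phi=O(|k|^{-1/6})$ at infinity in $|\arg k|\le\pi$. Cauchy's formula in the slit plane then gives (c). ∎

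We next continue these integrals to $|\arg s|<4\pi/3$. Replace $(0,\infty)$ by $\gamma_s=\sigma\,\mathcal C_{\sigma,\sigma}$, with $\arg k=\arg\sigma+\arg(k/\sigma)$. Put $\mathbf e_k=\sigma^{-1/2}e_{k/\sigma}$. From now on $H$ and $R_\pm$ are evaluated at $(\sigma,\sigma)$ unless stated otherwise. Then

$$\langle\mathbf e_k,\mathbf e_l\rangle=\frac1{k+l},\qquad H=\frac1{2\pi}\int_{\gamma_s}e^{-k-2\beta/k}\,\mathbf e_k\otimes\mathbf e_k\,dk .$$

For $k,l\in\gamma_s$, $0<x\le1$ and $v\in\mathbb C$, the following bounds hold uniformly on closed subsectors in $s$:

$$\begin{gathered}\|\mathbf e_k\|\le C|k|^{-1/2},\qquad |k+l|\ge c(|k|+|l|),\qquad |e^{-\beta/k}|\le e^{C|\sigma|},\\ |e^{-kx}|\le e^{C|\sigma|-c|k|x},\qquad |\psi_k(v)|\le C|k|^{-1/6}e^{C|\sigma|+C|k|^{1/2}|v|^{3/2}}.\end{gathered} \tag{16}$$

Only the last bound needs comment. For $|k|\ge|\sigma|$ it follows from $|\operatorname{Ai}(z)|\le Ce^{|z|^{3/2}}$. On the inner ray, $sk^{-2/3}$ has argument $\frac13\arg\sigma$. This is strictly inside the sector $|\arg z|\le\pi/3$, where $\operatorname{Ai}$ is bounded. So either the argument of $\operatorname{Ai}$ lies in that sector, or $|sk^{-2/3}|\le C|k^{1/3}v|$. The bound holds in both cases.

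These estimates are stable under small rotations of the contour. Hence $G^0_s$, for $x\ne y$, and

$$A(z)=\int_{\gamma_s}e^{-kx-\beta/k}\psi_k(-v)\,\mathbf e_k\,dk,\qquad A^\pm(z)=A(z)\pm A(Jz)$$

are holomorphic in $s$. Identity (15) persists for $l\in\gamma_s$, because both sides are holomorphic in $s$ and in $l/\sigma$ for $\operatorname{Re}(l/\sigma)>0$.

**Proposition 13.** For $s>0$, the kernel of $(P+s)^{-1}$ is

$$G_s(z,z')=G^0_s(z,z')-\frac1{4\pi}\sum_\pm\big\langle A^\pm(z),R_\pm A^\pm(z'^*)\big\rangle. \tag{17}$$

*Proof.* Write $\hat g(k)=\langle\mathbf e_k,g\rangle$. If $g\in L^2\cap L^\infty$, then $\hat g(k)=O(1/k)$. Hence

$$\langle A(z),g\rangle=\int_0^\infty e^{-kx-\beta/k}\psi_k(-v)\hat g(k)\,dk$$

extends to a bounded continuous function on $\overline\Omega$.

Fix $z'\in\Omega$. The functions $R_\pm A^\pm(z'^*)$ are bounded, because $A^\pm(z'^*)$ is bounded and $H$ maps $L^2$ into $L^\infty$. So the term subtracted in (17), which we call $\Psi(z)$, is bounded and continuous on $\overline\Omega$. It is a smooth solution of $(v\partial_x-\partial_v^2+s)\Psi=0$ in $\Omega$.

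Let $z=(0,v)$ with $v\ge0$. Lemma 12(c) says that $\langle A(z),\mathbf e_l\rangle=2\pi e^{\beta/l}\psi_l(v)$. Integrating in $l$ and using Lemma 12(a), we get

$$\langle A(z),Hg\rangle=\langle A(Jz),g\rangle,\qquad \langle A(z),A(z'^*)\rangle=2\pi G_s^0(z,z').$$

The first identity gives $\langle A^\pm(z),g\rangle=\langle A(z),(I\pm H)g\rangle$. The second then gives $\Psi(z)=G^0_s(z,z')$. By the symmetry $J$, this equality also holds for $z=(1,v)$ with $v\le0$.

The process $Z$ exits through these two half-lines. Itô's formula therefore gives $\Psi(z)=\mathbb E_z[e^{-sT}G_s^0(Z_T,z')]$. The strong Markov property now yields (17). ∎

Call $\varphi_1,\varphi_2\in C_c(\Omega)$ a *separated pair* if their supports have disjoint $x$-projections. For such a pair, analytic continuation gives

$$\langle\varphi_1,(P+s)^{-1}\varphi_2\rangle=\iint\varphi_1(z)G_s(z,z')\varphi_2(z')\,dz\,dz',\qquad|\arg s|<\tfrac{4\pi}3. \tag{18}$$

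The singular Laurent coefficients of $(P+s)^{-1}$ have finite rank. They therefore have $L^2$ kernels and are determined by separated pairs. Since $0$ is not an eigenvalue, all poles of the resolvent are simple and lie among the points $s=-\lambda_j$.

## 6. The eigenfunctions

Fix $j$. Take $s=-\lambda_j$ with $|\arg s|\le\pi$, and let $\epsilon=\pm$ be the sign for which $D_\epsilon(\lambda_j)=0$. Put $\Lambda=|\lambda_j|^{3/4}\asymp|\sigma|$. Constants in this section do not depend on $j$.

### The residue

The operator $\tau_\epsilon(ab)R_\epsilon(a,b)$ is holomorphic in $(a,b)$. Since the zero of $\tau_\epsilon$ is simple, $\ker(I+\epsilon H)$ is one-dimensional and $a\mapsto R_\epsilon(a,\sigma)$ has a simple pole at $a=\sigma$. The residue is symmetric and has range in this kernel. It therefore equals $g\otimes g$ for some $g\ne0$ with $g=-\epsilon Hg$.

Apply $\langle g,\cdot\rangle$ to the constant Laurent coefficient of $(I+\epsilon H)R_\epsilon=I$. This gives $\epsilon\langle g,(\partial_aH)g\rangle=1$. Since $(\partial_aH)g=\partial_r(Hg)=-\epsilon\,\partial_rg$, we obtain $g(0)^2=2$. Choose the sign of $g$ so that $g(0)=-\sqrt2$.

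The residue of $R_\epsilon(\sigma,\sigma)$ in the variable $s$ is

$$\frac{\sigma}{d\mu/ds}\,g\otimes g=\frac{2s}{3\sigma}\,g\otimes g.$$

Cauchy's formula on $\partial\Delta_j$ and Proposition 11 give $\|g\|\le e^{C\Lambda}$. By (17), the residue of $G_s(z,z')$ is $\phi_j(z)\phi_j(z'^*)$, where we define

$$\phi_j(z)=\sqrt{\lambda_j/(6\pi)}\;\sigma^{-1/2}\,\langle A^\epsilon(z),g\rangle. \tag{19}$$

Put $\rho(l)=\epsilon\,e^{-l-2\beta/l}\hat g(l)$. The equation $g=-\epsilon Hg$ reads $g=-\frac1{2\pi}\int_{\gamma_s}\rho(l)\mathbf e_l\,dl$. Together with (16), it gives

$$\hat g(k)=-\frac1{2\pi}\int_{\gamma_s}\frac{\rho(l)}{k+l}\,dl,\qquad \int_{\gamma_s}\rho\,dl=2\sqrt2\,\pi\sigma^{1/2},\qquad |\rho(l)|\le|l|^{-1/2}e^{C\Lambda-c|l|}. \tag{20}$$

### Behavior at the singular point

**Lemma 14.** There is $\xi_0>0$, independent of $j$, such that $\phi_j=x^{1/6}F_j(x^{1/3},v/x^{1/3})$ for $0<x<\xi_0^3$. Here $F_j$ is holomorphic on $\{|\xi|<\xi_0\}\times\mathbb C$, and $|F_j|\le e^{C\Lambda}$ for $\zeta$ in any fixed compact set. Moreover, $F_j(0,\zeta)=\sqrt{4\pi\lambda_j/3}\,U(\zeta)$.

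*Proof.* By the first identity in (20), $\langle A^\epsilon(z),g\rangle$ is the integral of the left side of (15) against $\rho(l)\,dl$. On the right side of (15), substitute $k\to k/x$, $x=\xi^3$ and $v=\xi\zeta$. This gives

$$\langle A^\epsilon(z),g\rangle=x^{1/6}\int_{\gamma_s}\rho(l)\,U_l(\xi,\zeta)\,dl,$$

where

$$U_l(\xi,\zeta)=\frac1{2\pi i}\int_{\mathcal K}\frac{e^{k+\beta\xi^3/k}\,k^{-1/6}\operatorname{Ai}(k^{1/3}\zeta+s\xi^2k^{-2/3})}{k-l\xi^3}\,dk .$$

The radius of $\mathcal K$ can be any number larger than $|l\xi^3|$, so $U_l$ is entire in $(\xi,\zeta)$.

For $|\xi|\le1$ choose the radius $1+|\xi|^3(|l|+\Lambda)$. On this loop,

$$|k-l\xi^3|\ge1,\qquad |\beta\xi^3/k|\le\Lambda,\qquad |s\xi^2k^{-2/3}|^{3/2}\le\Lambda.$$

Hence $|U_l|\le\exp(C\Lambda+2|\xi|^3|l|)$ for bounded $\zeta$. By (20), the $l$-integral converges and has the required bound if $\xi_0$ is small.

Finally, Hankel's formula for $1/\Gamma$ gives $U_l(0,\zeta)=U(\zeta)$. The value of $F_j(0,\zeta)$ follows from (19) and (20). ∎

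**Proof of Theorem 1.** Since $U(0)\ne0$, Lemma 14 shows that $\phi_j\not\equiv0$. By (18), the resolvent has a pole at $s=-\lambda_j$. Its residue is the Riesz projection $\Pi_j$, which thus has the rank-one kernel $\phi_j(z)\phi_j(z'^*)$. So $\lambda_j$ is an algebraically simple eigenvalue with eigenfunction $\phi_j$. Section 5 showed that there are no other eigenvalues.

By (19), $\phi_j\circ J=\epsilon\phi_j$. Zeros of $D_+$ are the poles of $w$, and zeros of $D_-$ are the zeros of $w$. The principal eigenvalue has the smallest modulus. Its eigenfunction is positive, hence even, so it is a pole. The assertions (3) follow from (7), Lemma 8 and Proposition 10. ∎

### Global bounds

**Lemma 15.** We have $\|\phi_j\|_{L^1\cap L^\infty}\le e^{C\Lambda}$. Each point of $\Omega$ has a complex neighborhood, independent of $j$, on which $\phi_j$ is holomorphic and bounded by $e^{C\Lambda}$.

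*Proof.* By (16) and (20), $|\hat g(k)|\le e^{C\Lambda}\min(|k|^{-1/2},|k|^{-1})$. Also $C|k|^{1/2}|v|^{3/2}-c|k|x\le C'|v|^3/x$. With $\mathsf d(x)=\min(x,1-x)$, formula (19) therefore gives

$$|\phi_j(x,v)|\le\exp\big(C\Lambda+C|v|^3/\mathsf d(x)\big).$$

The bounds (16) also hold for complex $x$ near a fixed point of $(0,1)$. This proves the second assertion.

In particular, $|\phi_j|\le e^{C\Lambda}$ on $\mathcal R=\{|v|^3\le\Lambda\,\mathsf d(x)\}$. Start $Z$ outside $\mathcal R$, and let $T'$ be its hitting time of $\mathcal R$. Before $T\wedge T'$ the velocity keeps its sign, and $|\dot X|\ge(\Lambda\,\mathsf d(X))^{1/3}$. Hence

$$T\wedge T'\le\int_0^1(\Lambda\,\mathsf d(x))^{-1/3}dx=C\Lambda^{-1/3}.$$

The process $e^{\lambda_jt}\phi_j(Z_t)\mathbf 1_{t<T}$ is a right-continuous martingale. Since $|\lambda_j|\Lambda^{-1/3}=\Lambda$, optional stopping gives $\|\phi_j\|_\infty\le e^{C\Lambda}\sup_{\mathcal R}|\phi_j|$. The $L^1$ bound follows from (6) with $t=1/|\lambda_j|$. ∎

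## 7. Convergence of the expansions

**Proof of Theorem 2.** Biorthogonality follows from $\Pi_i\Pi_j=\delta_{ij}\Pi_j$, and the norm bound is Lemma 15. For $t$ in a compact subset of $\{|\arg t|<\pi/6\}$, (3) gives $\operatorname{Re}(\lambda_jt)\ge c|\lambda_j|$. Moreover,

$$\sum_j\exp\big(C|\lambda_j|^{3/4}-c|\lambda_j|\big)<\infty. \tag{21}$$

So both series converge as claimed. It remains to identify the sum in (4).

Take a separated pair and put $\mathcal M(s)=\langle\varphi_1,(P+s)^{-1}\varphi_2\rangle$. By (16)–(18) and Proposition 11,

$$|\mathcal M(s)|\le e^{C|s|^{3/4}}\qquad\text{for large }s\text{ with }-s\notin\textstyle\bigcup_j\Delta_j. \tag{22}$$

For $t,\varepsilon>0$, Fubini's theorem gives

$$\frac1{2\pi i}\int_{\operatorname{Re}s=1}e^{st+\varepsilon s^2}\mathcal M(s)\,ds=\int_0^\infty\frac{e^{-(t-t')^2/(4\varepsilon)}}{\sqrt{4\pi\varepsilon}}\langle\varphi_1,S_{t'}\varphi_2\rangle\,dt'.$$

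The right side tends to $\langle\varphi_1,S_t\varphi_2\rangle$ as $\varepsilon\to0$.

On the left, (22) and the factor $e^{\varepsilon s^2}$ allow us to deform the contour to the rays $\arg s=\pm7\pi/12$. No pole is crossed. On these rays $\operatorname{Re}s\le-c|s|$ and $\operatorname{Re}s^2\le0$, so we may let $\varepsilon\to0$ by dominated convergence.

Now close the contour on the left by arcs of $|s|=r$, with detours around the discs $-\Delta_j$. These arcs have length $O(r)$, and on them the integrand is $O(e^{-ctr+Cr^{3/4}})$. Letting $r\to\infty$, the residue theorem gives

$$\langle\varphi_1,S_t\varphi_2\rangle=\sum_je^{-\lambda_jt}\langle\varphi_1,\Pi_j\varphi_2\rangle .$$

Thus (4) holds for $x\ne y$, and everywhere by continuity. Integrating against $f_0$ gives (5). ∎

**Proof of Corollary 4.** If all $\alpha_j$ vanish, then $S_tf_0=0$ for all $t>0$. Since $S_tf_0\to f_0$ in distributions as $t\to0$, this forces $f_0=0$.

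The upper bounds follow from (5) and (21). The lower bounds follow from $\int f(t,z)\phi_j(z^*)\,dz=\alpha_je^{-\lambda_jt}$. If $0\ne f_0\ge0$, then $\alpha_1\neq0$, because $\phi_1$ is a multiple of a positive function. Density follows from (5) and strong continuity. ∎

**Proof of Theorem 3.** We have $|\alpha_j|\le\exp(C|\lambda_j|^{3/4})\|f_0\|_{L^p}$. By Lemma 15 and (21), the series (5) converges uniformly in a complex neighborhood of each point of $(0,\infty)\times\Omega$. So $f$ is real analytic there.

By Lemma 14 and (21), the series

$$F(t,\xi,\zeta)=\sum_j\alpha_je^{-\lambda_jt}F_j(\xi,\zeta)$$

converges locally uniformly on the stated domain. Its value at $\xi=0$ is $\mathfrak c(t)U(\zeta)$.

Let $f_0\ne0$, and let $\kappa$ be as in Corollary 4. As $t\to+\infty$, the function $e^{\kappa t}\mathfrak c(t)$ differs by $o(1)$ from a finite, nonempty sum of exponentials $e^{-it\operatorname{Im}\lambda_j}$ with distinct frequencies and nonzero coefficients. Such a sum does not tend to zero. Hence the holomorphic function $\mathfrak c$ is not identically zero, and its zeros are isolated. ∎
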